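\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}
\newenvironment{Proof}{\par\noindent\textbf{Proof:}}{\hfill$\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fl}{\mathbb{F}_l}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\begin{center}
{\bf \Large The Representational Assembly and the Sylow Subgroups of the Absolute Galois Group}
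\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Fix a prime $l$, and let $F$ be a field of characteristic different from $l$, with separable closure $F_s$ and absolute Galois group $G$. Since the proof of the Bloch--Kato conjecture, the mod-$l$ $K$-groups of $F$ have been accessible through a spectral sequence built from the cohomology of $G$. Carlsson \cite{C11} proposed that the completed spectrum $KF^{\wedge}_l$ itself should be recoverable from the representations of $G$.

Suppose that $F$ is {\em geometric}, meaning that it contains a separably closed subfield $k$. Extension of scalars followed by Galois descent turns a continuous $k$-linear representation of $G$ into an $F$-vector space. This gives a map of commutative $S$-algebras $KRep_k[G]\to KF$. Dimension mod $l$ maps both to the Eilenberg--MacLane spectrum $\HH$ of $\Fl$, and derived completion along these maps produces the {\em representational assembly}
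$$\alpha_F: KRep_k[G]^{\wedge}_{\HH}\longrightarrow KF^{\wedge}_l .$$
The main theorem of \cite{C11} is that $\alpha_F$ is an equivalence when $G$ is abelian and topologically finitely generated. That paper also treats surjectivity on $\pi_1$. It conjectures that an equivariant refinement $\alpha^{rep}$, in which rings are replaced by Green functors, is an equivalence for every geometric field, and that the same holds for twisted versions in which $G$ acts on $k$. (We refer throughout to the arXiv version; see its \S\S 5--8.) Lyo \cite{Lyo} verified a twisted conjecture for Laurent series over a finite field. In \cite{C13}, Carlsson conjectured that $\alpha_F$ itself is always an equivalence, and for pro-$l$ groups $G$ reduced this to a rigidity statement. Carlsson and Joshua \cite{CJ} announced a proof of that statement, and with it of the conjecture for pro-$l$ groups.

We show that these conjectures are false, and we determine for which fields they hold.

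\begin{itemize}
\item For every geometric field, $\alpha_F$ has a section up to homotopy. In particular it is surjective on all homotopy groups (Theorem \ref{section}).
\item {\bf The map $\alpha_F$ is an equivalence if and only if the Sylow $l$-subgroups of $G$ are abelian.} When they are not, the kernel of $\pi_1(\alpha_F)$ is not even finitely generated over $\Z_l$ (Theorems \ref{abelian} and \ref{nonabelian}). So the conjecture fails, at every prime, for $\mathbb{C}(t)$ and for every complex function field of positive dimension.
\item Passing to Green functors does not help. For a geometric field, the fixed points of $\alpha^{rep}$ are the maps $\alpha_{F'}$ for the finite separable extensions $F'$ of $F$, and the same criterion applies (Theorem \ref{equivariant}).
\item Let $F$ be arbitrary, and let $k\subseteq F_s$ be a separably closed subfield stable under $G$. The twisted map $\alpha^{rep}$ can be an equivalence only if the Sylow $l$-subgroups of $Gal(F_s/Fk)$ are abelian. This condition is also sufficient, except possibly when $l=2$ and $k\cap F$ is formally real (Theorem \ref{twisted}). In particular the conjecture of \cite{C11} in positive characteristic holds for $\mathbb{F}_q((t))$ and fails for $\mathbb{F}_q(t)$.
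\end{itemize}

The second result contradicts the announcement in \cite{CJ}. We use nothing from that preprint. In Remark \ref{rigidity} we give a separate elementary counterexample to its rigidity theorem, in the generality in which it is stated.

The idea is as follows. Let $\m$ be the augmentation ideal in the mod-$l$ representation ring $R$ of $G$. We prove that $\m=\m^2$. It follows that $\pi_1$ of the completion, taken mod $l$, is the kernel of the multiplication $\m\otimes_R\m\to\m$. The conjecture predicts that this kernel is $F^*/l$, which is the contribution of the one-dimensional characters. But a Heisenberg representation is induced from two different subgroups, and so lifts to $\m\otimes_R\m$ in two ways. We detect the difference of the two lifts by a ring homomorphism which discards all irreducible representations of dimension greater than one. This calculation, in Section \ref{example}, is elementary. A transfer argument then carries it to all fields with non-abelian Sylow subgroups.

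\section{Preliminaries}

For an abelian group or spectrum $M$, we write $M/l$ for the cokernel or cofiber of multiplication by $l$. Homomorphisms and representations of profinite groups are continuous, and subgroups are closed.

Let $A\to B$ be a map of connective commutative $S$-algebras which is onto on $\pi_0$, with $B=\HH$. Let $I$ be its fiber, and $I^n$ the $n$-th smash power of $I$ over $A$. The derived completion \cite{C08} of an $A$-module $M$ is
$$M^{\wedge}=Tot\,(B^{\wedge_A(\bullet+1)}\wedge_AM)\simeq \operatorname{holim}_n\,(A/I^n)\wedge_A M .$$
It is an exact functor with $l$-complete values. We call $M$ {\em complete} if $M\to M^\wedge$ is an equivalence. The next lemma is standard. Its proof applies equally to equivariant spectra, with $B$ the Eilenberg--MacLane spectrum of the constant Green functor $\Fl$.

\begin{Lemma}\label{complete}
(a) If $B\wedge_AM$ is $n$-connective, then $M^\wedge$ is $(n-1)$-connective. In particular, a map which becomes an equivalence after applying $B\wedge_A-$ induces an equivalence of completions.

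(b) If $M$ is bounded below, and each $\pi_iM$ has a finite filtration whose quotients are $\pi_0B$-modules, then $M$ is complete.
\end{Lemma}
\begin{Proof}
The layers of the tower are $I^s\wedge_AB\wedge_AM$, which gives (a). For (b), $B$-modules are complete, and hence so are the Postnikov sections of $M$. Now apply (a) to the connective covers of $M$.
\end{Proof}

In particular, if $\pi_0M$ is $\Z$ or $\Z_l$ for a connective $A$-algebra $M$ augmented to $B$, then $M/l$ is complete, and so $M^\wedge\simeq M^\wedge_l$. This identifies the target of $\alpha_F$.

By Suslin's theorems \cite{Suslin}, $\kappa=Kk^\wedge_l$ has homotopy $\Z_l[\beta]$ with $|\beta|=2$. Until Section \ref{twistedsec} we extend scalars from $Kk$ to $\kappa$ without changing notation. This is a mod-$l$ equivalence and affects no completion. For a $\kappa$-module $M$, put
$$\overline M=M\wedge_\kappa\HH=M/(l,\beta).$$
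By Nakayama's lemma, $M\mapsto\overline M$ detects connectivity and equivalences among bounded below $l$-complete modules.

Write $A_G=KRep_k[G]$, and let $R_G$ be the representation ring {\em reduced mod $l$}. By d\'evissage $A_G$ is a free $\kappa$-module on the irreducible representations, so $\overline{A_G}$ is the discrete ring $R_G$.

\begin{Remark}{\em
We use Quillen's $K$-theory of the abelian category of representations. In positive characteristic this can differ from the direct sum $K$-theory, but the completions agree. Indeed, for a finite group $Q$ with Sylow $l$-subgroup $Q_l$, the representation $\Ind_{Q_l}^Q1$ is projective, so tensoring with it splits exact sequences. The two theories therefore agree after inverting the representations of dimension prime to $l$, and this does not change the completion. The same applies to semilinear representations.}
\end{Remark}

We use the norm residue theorem \cite{Voevodsky} and the motivic spectral sequence \cite{FS} in the following form; see \cite[Chapter VI, \S4]{Weibel}.

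\begin{Theorem}\label{motivic}
Suppose that $F$ contains a primitive $l$-th root of unity. Then $K^M_*(F)/l\cong H^*(G,\Fl)$. The group $H^i(F,\Z/l(j))$ is isomorphic to $H^i(G,\Fl)$ for $i\le j$, and vanishes for $i>j$. There is a natural spectral sequence $H^i(F,\Z/l(j))\Rightarrow K_{2j-i}(F;\Z/l)$, compatible with multiplication by symbols. If $F$ is geometric, then $K_*(F;\Z/l)\cong (K^M_*(F)/l)[\beta]$, so that $\pi_*\overline{KF}\cong K^M_*(F)/l$.
\end{Theorem}

The last assertion holds because the $E_2$-term is spanned by products of symbols and powers of $\beta$, which are permanent cycles.

Finally, we recall some facts about free pro-$l$ groups \cite{RZ}. Their subgroups are free. A subgroup of index $n$ in a free group of rank $r$ has rank $1+n(r-1)$. The centralizer of a non-trivial element is procyclic.

\section{The augmentation ideal}

Let $\mu\subset k^*$ be the group of $l$-power roots of unity, and put $X(G)=\Hom(G,\mu)$. Following \cite{C11}, but at the prime $l$ only, we call a profinite group {\em totally torsion free} if $X(H)$ is divisible for all its subgroups $H$. Free pro-$l$ groups have this property, and by Kummer theory so do absolute Galois groups of geometric fields. All groups in this section are assumed to be totally torsion free. Let $\m_G$ be the kernel of $\dim:R_G\to\Fl$.

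A Green functor form of the next result, for pro-$l$ groups, is in \cite[\S7]{C11}. We need it for the ring $R_G$ itself.

\begin{Proposition}\label{idempotent}
For every subgroup $H\subseteq G$ we have $\m_H=\m_G\m_H$. In particular $\m_G=\m_G^2$ and $\m_H=\m_GR_H$.
\end{Proposition}
\begin{Proof}
Since $R_H$ is the colimit of the rings $R_U$ over the open subgroups $U\supseteq H$, we may assume that $H$ is open. By Brauer's theorem in dimension zero \cite[Proposition 1.5]{Deligne}, $\m_H$ is spanned by elements $\Ind_V^H(\chi-1)$, with $V$ open and $\chi:V\to k^*$ a character. (In positive characteristic, apply the decomposition map, which is surjective \cite[\S16.1]{Serre}.) Induction is $R_G$-linear, so it is enough to show that $\chi-1\in\m_G\m_V$.

Let $d=[G:V]$. Choose $n$ with $l^n>d$, and a character $\eta$ with $\eta^{l^n}=\chi$. The restriction of $W=\Ind_V^G\eta$ to $V$ has $\eta$ as a constituent, so
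$$\sum_i(-1)^i[\Lambda^iW]\,\eta^{d-i}=0\quad\mbox{in }R_V.$$
Modulo $\m_GR_V$ we may replace $[\Lambda^iW]$ by $\binom di$. Hence $(\eta-1)^d\in\m_GR_V$, and $\chi-1=(\eta-1)^{l^n}\in\m_G\m_V$.
\end{Proof}

Completion at an idempotent ideal has been studied in general by Hebestreit and Scholze \cite{HS}. We prove the little that we need. Let $R$ be a commutative $\Fl$-algebra with an ideal $\m=\m^2$ such that $R/\m=\Fl$. Let $\widehat R$ be its derived completion, and put
$$\widetilde\m=\m\otimes_R\m,\qquad T(R)=\ker(\widetilde\m\to\m).$$

\begin{Lemma}\label{Rhat}
(a) $\widehat R$ is connective, with $\pi_0\widehat R=\Fl$ and $\pi_1\widehat R=T(R)$. The fiber $E$ of $R\to\widehat R$ satisfies $\Fl\otimes^L_RE=0$.

(b) If $R\to R'$ is a map of such rings with $\m'=\m R'$, then $R'\otimes_R^L\widehat R\simeq\widehat{R'}$ and $\widetilde\m\otimes_RR'\cong\widetilde{\m'}$.

(c) If $A$ is a connective commutative $\kappa$-algebra with $\overline A=R$, then $\overline{A^\wedge}\simeq\widehat R$, naturally in $A$.
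\end{Lemma}
\begin{Proof}
(a) Let $I^n$ be the $n$-th derived tensor power of $\m$. Since $\m/\m^2=0$, the layer $\Fl\otimes^L_RI^n=(\Fl\otimes^L_R\m)^{\otimes n}$ is $n$-connective. So the fiber of $\widehat R\to R/I^n$ is $n$-connective. Taking $n=2$ gives $\pi_0$ and $\pi_1$. The cofiber of $E\to I^n$ is that same fiber, so $\Fl\otimes^L_RE$ is $(n-1)$-connective for every $n$.

(b) The $R'$-algebra $R'\otimes^L_R\widehat R$ has $\pi_0=\Fl$, so it is complete. By (a), the map to it from $R'$ is an equivalence after applying $\Fl\otimes^L_{R'}-$. It is therefore $\widehat{R'}$.

The second statement is familiar from almost ring theory \cite[\S2.1]{GR}. The kernel $N$ of the surjection $\m\otimes_RR'\to\m'$ is killed by $\m$, hence by $\m'$. Both ideals are idempotent, so $\m\otimes_RN=0=N\otimes_{R'}\m'$. Thus $\widetilde\m\otimes_RR'\cong\m\otimes_R\m'\cong\m'\otimes_{R'}\m'$.

(c) By exactness, $\overline{A^\wedge}$ is the completion of the $A$-module $R$. The $R$-algebra $\HH\wedge_AR=\HH\wedge_\kappa\HH$ has finitely many non-zero homotopy groups, all killed by $\m$. So (a) gives
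\begin{equation}\label{acyclic}
\HH\wedge_AE=(\HH\wedge_AR)\otimes^L_RE=0 .
\end{equation}
As $\widehat R$ is a complete $A$-module, Lemma \ref{complete} finishes the proof.
\end{Proof}

We write $T(G)=T(R_G)$, so that
\begin{equation}\label{pione}
\overline{A_G^\wedge}\simeq\widehat R_G,\qquad \pi_1\overline{A_G^\wedge}\cong T(G).
\end{equation}
The lemma also applies to the group ring $\Fl[X(G)]$. We let $T_0(G)\subseteq T(G)$ be the image of $T(\Fl[X(G)])$.

The groups $\widetilde\m_G$, $T(G)$ and $T_0(G)$ are contravariant in $G$. For $U$ open in $G$, Proposition \ref{idempotent} and Lemma \ref{Rhat}(b) give $\widetilde\m_U=\widetilde\m_G\otimes_{R_G}R_U$, and we define
$$\tr_U^G=id\otimes\Ind_U^G:\widetilde\m_U\to\widetilde\m_G.$$
This lifts induction, so it carries $T(U)$ to $T(G)$. Write $c_g(z)=g^{-1}zg$. Conjugation acts trivially on $R_G$, so the Mackey formula for representations gives, for any homomorphism $h:S\to G$,
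\begin{equation}\label{mackey}
h^*\tr_U^Gy=\sum_{g\in h(S)\backslash G/U}\tr_{S_g}^S\,(c_gh)^*y,\qquad S_g=h^{-1}(gUg^{-1}).
\end{equation}

\section{An example}\label{example}

From now on $S$ denotes the free pro-$l$ group on two generators $u,v$. We will show that $T(S)$ is larger than $T_0(S)$.

Let $C=\Fl[\mu]$, with augmentation ideal $\cc$, and let $\nu=\sum_{\zeta^l=1}[\zeta]\in\cc$. Every element of $\cc$ is nilpotent, so $\nu\notin\nu\cc$. Thus $\nu C/\nu\cc$ is one-dimensional, and we identify it with $\Fl$ by sending $\nu$ to $1$.

Define an additive map $\varphi:R_S\to C$ by sending a one-dimensional character $\chi$ to $[\chi(v)]$, and every other irreducible representation to $0$. The latter have dimension divisible by $l$, so $\varphi(\m_S)\subseteq\cc$. Let $J\subseteq R_S$ be the ideal spanned by the representations induced from proper open subgroups.

\begin{Lemma}\label{ringmap}
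We have $\varphi(J)\subseteq\nu C$, and $\varphi$ induces a ring homomorphism $R_S\to C/\nu C$.
\end{Lemma}
\begin{Proof}
A representation induced from a proper open subgroup is induced from the kernel of some character $\lambda$ of order $l$. It is then unchanged by tensoring with $\lambda$. So the sum of its one-dimensional constituents is a multiple of $1+\lambda+\dots+\lambda^{l-1}$ in $\Fl[X(S)]$, and $\varphi$ takes this element to $\nu$ or to $0$. This proves the first claim.

Irreducible representations of $l$-groups are monomial, so $R_S=\Fl[X(S)]+J$. The second claim follows, since $\varphi$ is multiplicative on $\Fl[X(S)]$ and $J$ is an ideal.
\end{Proof}

For $a,b\in\m_S$ and $r\in R_S$, the lemma shows that $\varphi(ar)\varphi(b)$ and $\varphi(a)\varphi(rb)$ are both congruent to $\varphi(a)\varphi(r)\varphi(b)$ modulo $\nu\cc$. We therefore have a well-defined map
$$\theta:\widetilde\m_S\to\cc/\nu\cc,\qquad\theta(a\otimes b)=\varphi(a)\varphi(b).$$
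It has the following properties.
\begin{itemize}
\item[(i)] It carries $T(S)$ into $\nu C/\nu\cc=\Fl$.
\item[(ii)] It kills transfers from proper open subgroups. These are sums of elements $a\otimes b$ with $b\in J$.
\item[(iii)] If $a,b\in\m_S\cap\Fl[X(S)]$, then $\theta(a\otimes b)=\varphi(ab)$. In particular $\theta$ kills $T_0(S)$.
\end{itemize}

Next we construct an element to which $\theta$ can be applied. For $\chi\in X(H)$, choose $\eta$ with $\eta^l=\chi$, and put $\langle\chi\rangle=(\eta-1)\otimes(\eta-1)^{l-1}\in\widetilde\m_H$. This is a lift of $\chi-1$.

Let $S_0$ be a free pro-$l$ group of rank two, with distinct maximal subgroups $H_i=\ker\lambda_i$, $i=1,2$. Put $N_i=\Ind_{H_i}^{S_0}1=\sum_{j=0}^{l-1}\lambda_i^j$. Choose generators $a_1\in H_1$ and $a_2\in H_2$ of $S_0$. Let $\rho$ be the $l$-dimensional Heisenberg representation, in which $a_1$ acts by $diag(1,\zeta,\dots,\zeta^{l-1})$, for $\zeta$ of order $l$, and $a_2$ permutes the coordinates cyclically. The eigenspaces of $a_1$ and of $a_2$ exhibit $\rho$ as an induced representation in two ways:
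$$\rho=\Ind_{H_1}^{S_0}\chi_1=\Ind_{H_2}^{S_0}\chi_2,\qquad\rho|_{H_1}=\chi_1N_2,\qquad\rho|_{H_2}=\chi_2N_1 .$$
The elements
$$x_i=\tr_{H_i}^{S_0}\langle\chi_i\rangle+\sum_{j=0}^{l-1}\langle\lambda_i^j\rangle\in\widetilde\m_{S_0}$$
both map to $(\rho-N_i)+(N_i-l)=\rho$ in $\m_{S_0}$. Hence $x=x_1-x_2$ lies in $T(S_0)$.

\begin{Proposition}\label{heisenberg}
Let $h:S\to S_0$ be a homomorphism. If $h$ is not surjective, then $\theta(h^*x)=0$. If $h$ is surjective and $h(v)\in H_2$, then $\theta(h^*x)=1$.
\end{Proposition}
\begin{Proof}
Put $n_i=\varphi(h^*N_i)$. This is $0$ if $h(v)\in H_i$, and $\nu$ otherwise. By (iii), the second term of $x_i$ contributes $n_i$ to $\theta(h^*x_i)$. If $h(S)\not\subseteq H_i$, the first term contributes nothing, by (\ref{mackey}) and (ii), and so $\theta(h^*x_i)=n_i$. If $h(S)\subseteq H_1$, then $n_1=0$, and (\ref{mackey}) and (iii) give
$$\theta(h^*x_1)=\varphi(h^*\rho)=[\chi_1(h(v))]\,n_2\equiv n_2\pmod{\nu\cc}.$$
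Symmetrically, $\theta(h^*x_2)=n_1$ if $h(S)\subseteq H_2$.

It follows that $\theta(h^*x)=0$ whenever $h(S)$ lies in $H_1$ or in $H_2$. Otherwise $\theta(h^*x)=n_1-n_2$. If $h(S)$ lies in some other maximal subgroup, then $h^*\lambda_1$ and $h^*\lambda_2$ generate the same group, and $n_1=n_2$. If $h$ is surjective, then $h(v)$ lies in exactly one maximal subgroup. When that subgroup is $H_2$, we get $n_1-n_2=\nu$.
\end{Proof}

Taking $h$ to be the identity, we conclude that $T(S)\ne T_0(S)$.

\section{Surjectivity, and the case of an abelian Sylow subgroup}\label{surj}

In this section and the next, $F$ is geometric. Choose elements $a_i\in F^*$ which give a basis of $F^*/l$, and compatible systems of $l$-power roots of them. If $\Pi$ is the free abelian group on the indices $i$, these choices give a homomorphism $q\mapsto a^q$ from $\Pi[1/l]$ to $F_s^*$. The line $L_q=k\cdot a^q\subset F_s$ is a character of $G$. We obtain a map $\Pi[1/l]/\Pi\to X=X(G)$ of divisible $l$-torsion groups. By Kummer theory it is an isomorphism on $l$-torsion, and hence an isomorphism.

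View $X$ as the Picard groupoid with objects $q\in\Pi[1/l]$ and one morphism $q\to q'$ whenever $q'-q\in\Pi$. This morphism acts on the lines by multiplication by $a^{q'-q}\in F^*$. The multiplication maps $F_s\otimes_kL_q\to F_s$ are equivariant isomorphisms. They factor the symmetric monoidal functor from $X$ to $F$-lines as $X\to B\Pi\to BF^*$. So the composite $\kappa[X]\to A_G\to KF$ factors as
\begin{equation}\label{factor}
\kappa[X]\longrightarrow\kappa[B\Pi]\longrightarrow KF,
\end{equation}
where $\kappa[B\Pi]=\kappa\wedge B\Pi_+$, and where the loop corresponding to $i$ goes to $a_i\in K_1F$.

\begin{Theorem}\label{section}
The map $\alpha_F$ has a section as a map of $\kappa$-modules, up to homotopy. Moreover $\pi_1(\overline{\alpha_F})$ carries $T_0(G)$ onto $F^*/l$.
\end{Theorem}
\begin{Proof}
We first identify the completion of $\kappa[X]$, as is done for one variable in \cite[\S4]{C11}. We have $\kappa[B\Pi]=\kappa[X]\wedge_{\kappa[\Pi[1/l]]}\kappa$, and therefore
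$$\HH\wedge_{\kappa[X]}\kappa[B\Pi]=\HH\wedge B\Pi[1/l]_+\simeq\HH .$$
By Lemma \ref{complete}, $\kappa[X]^\wedge\simeq\kappa[B\Pi]^\wedge_l$. Thus the composite
\begin{equation}\label{composite}
\kappa[X]^\wedge\to A_G^\wedge\stackrel{\alpha_F}{\longrightarrow}KF^\wedge_l
\end{equation}
is the $l$-completion of the second map in (\ref{factor}). By Theorem \ref{motivic}, its effect on homotopy modulo $(l,\beta)$ is the natural surjection $\Lambda^*(\Pi/l)\to K^M_*(F)/l$. In degree one, this is the second assertion.

The $\kappa$-module $\kappa[B\Pi]$ is free on the exterior monomials in the $a_i$. Choose a set of monomials which maps to a basis of $K_*^M(F)/l$. The completed summand that they span is carried by (\ref{composite}) to $KF^\wedge_l$ by an equivalence. This gives the section.
\end{Proof}

\begin{Theorem}\label{abelian}
If a Sylow $l$-subgroup $P$ of $G$ is abelian, then $\alpha_F$ is an equivalence.
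\end{Theorem}
\begin{Proof}
Suppose first that $G=P$. Since $X$ is divisible, $P$ is a product of copies of $\Z_l$. Then $A_G=\kappa[X]$ and $H^*(G,\Fl)=\Lambda^*(\Pi/l)$. So the surjection in the preceding proof is an isomorphism, and $\alpha_F$ is an equivalence.

In general, by Theorem \ref{section} it is enough to show that $\pi_*(\overline{\alpha_F})$ is injective. By naturality and the case just treated, it is enough to show that $\pi_*\widehat R_G\to\pi_*\widehat R_P$ is injective. Proposition \ref{idempotent} and Lemma \ref{Rhat}(b) give
$$\widehat R_P=\operatorname{colim}_{U\supseteq P}\,R_U\otimes^L_{R_G}\widehat R_G ,$$
with $U$ open. Restriction to $U$ followed by induction is multiplication by $\Ind_U^G1$. Since $\m_G$ kills $\pi_*\widehat R_G$, this element acts as $[G:U]$, which is prime to $l$.
\end{Proof}

\section{The case of a non-abelian Sylow subgroup}

Let $\Gamma$ be a free pro-$l$ group of rank two. The following is a form of the known dichotomy between rigid and non-rigid fields; compare \cite{Ware}.

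\begin{Proposition}\label{freequotient}
If a Sylow $l$-subgroup $P$ of $G$ is not abelian, then some open subgroup $U\subseteq G$ of index prime to $l$ admits a surjection $\pi:U\to\Gamma$.
\end{Proposition}
\begin{Proof}
Let $L$ be the fixed field of $P$. Suppose that $a$ and $1-a$ are linearly dependent in $L^*/l$ for every $a\ne0,1$. Since $-1$ is an $l$-th power, we then have $K_2^M(L)/l=\Lambda^2(L^*/l)$, that is, $H^2(P,\Fl)=\Lambda^2H^1(P,\Fl)$. Now $P^{ab}$ is a product of copies of $\Z_l$, so $P\to P^{ab}$ induces isomorphisms on $H^1$ and $H^2$. The five-term exact sequence gives $H^1([P,P],\Fl)^P=0$. Hence $[P,P]=1$, contrary to hypothesis.

So there is an $a\in L$ with $a$ and $1-a$ independent. Let $U$ be the absolute Galois group of $F(a)$, which contains $P$. The $F(a)$-point $a$ of $\mathbb{P}^1_k-\{0,1,\infty\}$ gives a homomorphism from $U$ to the maximal pro-$l$ quotient of the fundamental group of this curve. That quotient is free of rank two \cite[XIII, 2.12]{SGA1}. The homomorphism is injective on $H^1(-,\Fl)$, and hence surjective.
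\end{Proof}

We will transfer classes from $U$ to $G$. To prevent the terms in the Mackey formula from cancelling, we need classes whose values we can prescribe. The retraction in the next proof is the one suggested by the theorems of Kurosh and M.~Hall on free groups.

\begin{Lemma}\label{interpolate}
Let $S_0\subseteq\Gamma$ be a subgroup of rank two, let $x\in T(S_0)$ be as in Section \ref{example}, and let $\mathcal F$ be a finite set of homomorphisms $S\to\Gamma$. There is a $y\in T(\Gamma)$ such that, for $h\in\mathcal F$,
$$\theta(h^*y)=\begin{cases}\theta((c_gh)^*x)&\mbox{if }c_gh(S)=S_0,\\0&\mbox{if $h(S)$ is not conjugate to $S_0$.}\end{cases}$$
\end{Lemma}
\begin{Proof}
First, $S_0$ is its own normalizer. For let $g$ normalize it, and put $S_1=\langle S_0,g\rangle$, which is free of some rank $e\ge2$. Every open subgroup between $S_0$ and $S_1$ is generated by three elements, so the rank formula bounds its index. Hence $[S_1:S_0]$ is finite, and $2=1+[S_1:S_0](e-1)$ forces $S_1=S_0$.

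The group $H^1(S_0,\Fl)$ is the colimit of the $H^1(V,\Fl)$ over open $V\supseteq S_0$. So there is an open $V_1\supseteq S_0$ having a basis which extends a basis of $S_0$. Call a coset $gV_1$ {\em good} for $h$ if it contains a $g_0$ with $c_{g_0}h(S)\subseteq S_0$. By compactness there is an open subgroup $V$, with $S_0\subseteq V\subseteq V_1$, such that for $h\in\mathcal F$ the inclusion $c_gh(S)\subseteq V$ can hold only when $gV_1$ is good for $h$.

We claim that there is a retraction $r:V\to S_0$ such that
\begin{equation}\label{retract}
r(w^{-1}zw)=1\quad\mbox{whenever }z\in S_0,\ w\in V_1-V,\ w^{-1}zw\in V .
\end{equation}
Let $Y=V_1/V$, with base point $*$. We lift the action of $V_1$ on $Y$ to an action on $Y\times S_0$ which commutes with right multiplication by $S_0$. A basis element $b$ acts by $b(p,s)=(bp,s)$, except that the two basis elements of $S_0$ act over the base point by $b(*,s)=(*,bs)$. These permutations lie in the wreath product of $S_0$ with a finite $l$-group, so they define a continuous action of $V_1$. Define $r$ by $z(*,1)=(*,r(z))$ for $z\in V$. Then $r$ is the identity on $S_0$. An element of $S_0$ which fixes a point $p\ne*$ acts trivially on the fiber over $p$, and this gives (\ref{retract}).

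Put $y=\tr_V^\Gamma r^*x$. By (\ref{mackey}) and property (ii),
$$\theta(h^*y)=\sum_{gV:\ c_gh(S)\subseteq V}\theta((rc_gh)^*x).$$
Only good cosets $g_0V_1$ contribute. Write $g=g_0w$ with $w\in V_1$. If $w\notin V$, then $rc_gh$ is trivial by (\ref{retract}), and the term vanishes. So the total contribution of $g_0V_1$ is $\theta((c_{g_0}h)^*x)$. By Proposition \ref{heisenberg}, this vanishes unless $c_{g_0}h(S)=S_0$, which proves the second case.

A subgroup of a profinite group is never conjugate to a proper subgroup of itself, and $S_0$ is its own normalizer. So if $c_gh(S)=S_0$, the possible elements $g_0$ are those of $gS_0$. There is then exactly one good coset, which proves the first case.
\end{Proof}

\begin{Proposition}\label{infinite}
Let $G$ be totally torsion free, and suppose that an open subgroup $U$ of index $d$ prime to $l$ admits a surjection $\pi:U\to\Gamma$. Then $T(G)/T_0(G)$ is infinite dimensional.
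\end{Proposition}
\begin{Proof}
Let $g_1,\dots,g_d$ represent $G/U$. Let $N$ be the normal core of $U$, and $Q$ a Sylow $l$-subgroup of $N$. Each of the maps $f_i=\pi c_{g_i}:Q\to\Gamma$ has open image.

We construct open normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ and elements $u_j,v_j\in Q$. We use the fact that a profinite group is not a finite union of subgroups of infinite index. Given $\Gamma_{j-1}$, proceed as follows.
\begin{itemize}
\item Choose $u_j\in\bigcap_if_i^{-1}(\Gamma_{j-1})$ with $f_i(u_j)\ne1$ for all $i$.
\item Choose $\Gamma_j\subset\Gamma_{j-1}$ containing none of the $f_i(u_j)$.
\item Choose $v_j\in\bigcap_if_i^{-1}(\Gamma_j)$ so that, for each $i$, the element $f_i(v_j)$ lies outside the procyclic centralizer of $f_i(u_j)$.
\end{itemize}
Define $s_j:S\to Q\subseteq G$ by $u\mapsto u_j$ and $v\mapsto v_j$, and put $h_{ij}=f_is_j$. The image of $h_{ij}$ is non-abelian, so it is free of rank two. It lies in $\Gamma_{j-1}$ but not in $\Gamma_j$, so images with different $j$ are not conjugate.

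The linear forms $\psi_j=\theta s_j^*:T(G)\to\Fl$ vanish on $T_0(G)$, by (iii). We show that $\psi_1,\dots,\psi_n$ are independent for every $n$. Since $Q$ acts trivially on $G/U$, formula (\ref{mackey}) gives
\begin{equation}\label{sum}
\psi_j(\tr_U^G\pi^*y)=\sum_{i=1}^d\theta(h_{ij}^*y)\qquad(y\in T(\Gamma)).
\end{equation}

Fix $j\le n$. As $d$ is prime to $l$, some conjugacy class of subgroups occurs among $h_{1j}(S),\dots,h_{dj}(S)$ with a multiplicity $e$ prime to $l$. Let $S_0$ belong to this class. The quotient $S_0/(S_0\cap\Gamma_j)$ is cyclic and non-trivial, so $S_0\cap\Gamma_j$ lies in a unique maximal subgroup $H_2$ of $S_0$. Choose another maximal subgroup $H_1$, and form $x\in T(S_0)$.

Whenever $c_gh_{ij}(S)=S_0$, we have $c_gh_{ij}(v)\in S_0\cap\Gamma_j\subseteq H_2$. So $\theta((c_gh_{ij})^*x)=1$, by Proposition \ref{heisenberg}. Apply Lemma \ref{interpolate} to the set of all $h_{ij'}$ with $j'\le n$. By (\ref{sum}), the resulting element $\tr_U^G\pi^*y$ has $\psi_j=e\ne0$, and $\psi_{j'}=0$ for the other $j'\le n$.
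\end{Proof}

\begin{Theorem}\label{nonabelian}
Let $F$ be a geometric field whose absolute Galois group has non-abelian Sylow $l$-subgroups. Then $(\ker\pi_1(\alpha_F))/l$ is infinite dimensional. In particular $\alpha_F$ is not an equivalence, even mod $l$.
\end{Theorem}
\begin{Proof}
Let $\Phi$ be the fiber of $\alpha_F$. By Theorem \ref{section}, $A_G^\wedge\simeq KF^\wedge_l\vee\Phi$. By (\ref{pione}) and Lemma \ref{Rhat}(a), $\overline\Phi$ is $1$-connective. Hence so is $\Phi$, and
$$(\pi_1\Phi)/l=\pi_1\overline\Phi=\ker(T(G)\to F^*/l).$$
Since $T_0(G)$ maps onto $F^*/l$, this kernel maps onto $T(G)/T_0(G)$. Now apply Propositions \ref{freequotient} and \ref{infinite}.
\end{Proof}

\begin{Corollary}
If $F$ is a finitely generated transcendental extension of $k$, then $\alpha_F$ is not an equivalence. The same is true of the fixed field of a Sylow $l$-subgroup of $G$, whose absolute Galois group is pro-$l$.
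\end{Corollary}
\begin{Proof}
A transcendental element defines a homomorphism $G\to\Gamma$, as in Proposition \ref{freequotient}. Its image is open, and hence not abelian.
\end{Proof}

\begin{Remark}\label{rigidity}{\em
The first main theorem of \cite{CJ} asserts that, for any smooth $k$-scheme $Y$ with $G$-action, the projection $Spec(F_s)\times Y\to Y$ induces an equivalence on Borel equivariant mod-$l$ $K$-theory. We take the Borel theory of $G$ to be the colimit of those of its finite quotients $Q$.

Let $Y$ be an elliptic curve with trivial action, and let $F=k(Y)$. The assertion would make $\operatorname{colim}_QK_0(Y\times BQ;\Z/l)\to K_0(Y_F)/l$ surjective, where $BQ$ is the geometric classifying space. But $\Pic(Y\times BQ)=\Pic(Y)\oplus\Hom(Q,k^*)$, and the second summand dies in $\Pic(Y_F)$. So classes in the image have determinant in the image of $\Pic(Y)/l$. The cokernel of $\Pic(Y)/l\to\Pic(Y_F)/l$ is $\End(Y)/l$, which is not zero.}
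\end{Remark}

\section{The equivariant assembly}

Let $F$ now be any field of characteristic different from $l$, and let $k\subseteq F_s$ be a separably closed subfield stable under $G$. We model $G$-spectra by spectral Mackey functors on finite continuous $G$-sets \cite{Barwick,BGS}. The fixed point functors $M\mapsto M^U$, for $U$ open, preserve limits and colimits and together detect equivalences. Smash products of connective objects are connective. Restriction to a closed subgroup is symmetric monoidal, and is computed by the colimits $M^H=\operatorname{colim}_{U\supseteq H}M^U$.

Let $\cA=K(G,k)$ be the commutative $G$-ring spectrum for which $\cA^U$ is the $K$-theory of semilinear representations of $U$ over $k$. Let $\cB=K(G,F_s)$, so that $\cB^U=K(F_s^U)$. Let $\cH$ be the Eilenberg--MacLane spectrum of the constant Green functor $\Fl$. Completion along the dimension maps to $\cH$ gives the map of \cite[\S\S7, 8]{C11},
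$$\alpha^{rep}:\cA^\wedge\longrightarrow\cB^\wedge\simeq\cB^\wedge_l .$$
The last equivalence holds by Lemma \ref{complete}, because $\pi_0\cB$ is the constant Green functor $\Z$.

\begin{Theorem}\label{equivariant}
Suppose that $k\subseteq F$. For every open $U\subseteq G$, the natural map $A_U^\wedge\to(\cA^\wedge)^U$ is an equivalence, which identifies $(\alpha^{rep})^U$ with the assembly for the field $F_s^U$. Hence $\alpha^{rep}$ is an equivalence if and only if the Sylow $l$-subgroups of $G$ are abelian.
\end{Theorem}
\begin{Proof}
Restriction to $U$ commutes with completion, so we may take $U=G$. Consider the $\cA$-algebra $\mathcal N=\overline\cA\otimes^L_{R_G}\widehat R_G$. By Proposition \ref{idempotent} and Lemma \ref{Rhat}(b), $\mathcal N^V=\widehat R_V$ for every open $V$. So $\pi_0\mathcal N$ is the constant Green functor $\Fl$, and $\mathcal N$ is complete.

Let $E$ be the fiber of $R_G\to\widehat R_G$. The fiber of $\overline\cA\to\mathcal N$ is $\cA\wedge_{A_G}E$, and by (\ref{acyclic})
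$$\cH\wedge_\cA(\cA\wedge_{A_G}E)=\cH\wedge_\HH(\HH\wedge_{A_G}E)=0 .$$
Thus $\overline{\cA^\wedge}\simeq\mathcal N$. Modulo $(l,\beta)$, the natural map is therefore an $A_G$-linear map $\widehat R_G\to\widehat R_G$ under $R_G$. It is an equivalence, because $\widehat R_G$ is the completion of $R_G$. The last assertion follows from Theorems \ref{abelian} and \ref{nonabelian}.
\end{Proof}

\section{The twisted case}\label{twistedsec}

We keep the notation of the last section, but no longer extend scalars to $\kappa$. Put $k_0=k\cap F$ and $G^0=Gal(F_s/Fk)$. The quotient $\Delta=G/G^0$ is the absolute Galois group of $k_0$. Representations are semilinear over $k$, and a {\em line} is a representation of dimension one. Let $\cI$ be the kernel of the dimension map from $\pi_0\cA$ to the constant Green functor $\Z$.

\begin{Lemma}\label{green}
We have $\cI=\cI^2+l\cI$.
\end{Lemma}
\begin{Proof}
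The quotient $\cI/(\cI^2+l\cI)$ is a module over the constant Green functor $\Fl$. So restriction to Sylow $l$-subgroups is injective on it, and we may assume that $G$ is pro-$l$.

We claim that an irreducible representation $W$ of dimension greater than one is induced from a proper subgroup. Let $Q$ be the finite image of $G^0$ in $GL(W)$, and let $Z\subseteq Q$ be the subgroup of scalars.

If $Q\ne Z$, then $G$ fixes a non-trivial element of $Q/Z$, since these are $l$-groups. Together with $Z$, a lift of this element generates a non-scalar abelian group normalized by $G$. Its weight spaces are permuted transitively by $G$, which proves the claim in this case.

If $Q=Z$, Galois descent shows that $\End_G(W)$ is a central division algebra over $k_0$ of degree $\dim W$. Let $k_1$ be a separable maximal subfield. The primitive idempotents of $k\otimes_{k_0}k_1$ cut $W$ into one-dimensional subspaces, which are permuted transitively by $G$. This proves the claim.

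So every irreducible representation is induced from a line. If $H$ has index $l$ in $H'$, then $\Ind_H^{H'}1$ is a sum of $l$ lines. Using a subnormal chain from $H$ to $G$, we conclude that $\cI(G)$ is spanned by the elements $\Ind_H^G(L-1)$, with $L$ a line.

The group $H^1(H,k^*)$ of lines is $l$-divisible, because its boundary map to $H^2(H,\mu_l)$ factors through $H^1(H,F_s^*)=0$. If $L=L_1^l$, then $L-1\equiv(L_1-1)^l$ modulo $l\cI(H)$. Since $\cI^2+l\cI$ is closed under induction, the lemma follows.
\end{Proof}

\begin{Proposition}\label{restrict}
The formation of $\cA^\wedge/l$ commutes with restriction to closed subgroups. Each of its homotopy Mackey functors has a finite filtration by modules over the constant Green functor $\Fl$.
\end{Proposition}
\begin{Proof}
Let $\mathbb I$ be the fiber of the dimension map from $\cA$ to the Eilenberg--MacLane spectrum of the constant Green functor $\Z$. By Lemma \ref{green}, $\cH\wedge_\cA\mathbb I$ is $1$-connective, and so $\cH\wedge_\cA\mathbb I^n$ is $n$-connective. The module $(\cA/\mathbb I^n)/l$ is a finite extension of $\cH$-modules, and hence complete. By Lemma \ref{complete}(a), the map $\cA^\wedge/l\to(\cA/\mathbb I^n)/l$ has $(n-1)$-connective fiber. The same holds for each closed subgroup, and both assertions are clear for $(\cA/\mathbb I^n)/l$.
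\end{Proof}

The first half of the next proof recovers a known fact about abelian normal subgroups of pro-$l$ Galois groups; see \cite{Quadrelli}.

\begin{Lemma}\label{descend}
Suppose that $G$ is pro-$l$, that $G^0$ is abelian, and that $\Delta$ is torsion free. Then $F^*\to(Fk)^*/l$ is onto.
\end{Lemma}
\begin{Proof}
Let $\omega$ be the cyclotomic character. For $\gamma\in G-G^0$, define an endomorphism of $G^0$ by $\delta(z)=\gamma z\gamma^{-1}z^{-\omega(\gamma)}$, and let $Z$ be its image. We claim that $Z=1$.

Suppose not. Since $\Delta$ is torsion free, $Z$ and $\gamma$ generate a semidirect product $Z\rtimes\langle\gamma\rangle$. This pro-$l$ group has a homomorphism to $\mu_l$ which is non-trivial on $Z$. That homomorphism is the Kummer class of some $c\in F_s^*$ fixed by $Z$ and $\gamma$. Let $U$ be the stabilizer of $c$, which is open, and let $\xi:U\to\Z_l(1)$ be a Kummer cocycle of $c$. On $U\cap G^0$ the cocycle $\xi$ is a homomorphism, and $\xi\delta=0$ there. For $z\in G^0$, choose $n$ with $z^{l^n}\in U$. Then $l^n\xi(\delta z)=\xi(\delta(z^{l^n}))=0$. So $\xi$ vanishes on $Z$, a contradiction.

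Thus $G$ acts trivially on $\Hom(G^0,\Z_l(1))$. For $b\in(Fk)^*$, let $[b]$ be its Kummer class in this torsion free group. If $b$ has $l^n$ conjugates over $F$, their product $c\in F^*$ has class $l^n[b]$. So $c=w^{l^n}$ with $w\in Fk$ and $[w]=[b]$. The cocycle $g\mapsto g(w)/w$ on $\Delta$ takes its values in $k^*$. By Hilbert's Theorem 90 we have $w\in F^*k^*$, and the lemma follows.
\end{Proof}

\begin{Theorem}\label{twisted}
If $\alpha^{rep}$ is an equivalence, then the Sylow $l$-subgroups of $G^0$ are abelian. The converse holds if $l$ is odd or $k_0$ is not formally real, and in particular in positive characteristic.
\end{Theorem}
\begin{Proof}
Suppose that $\alpha^{rep}$ is an equivalence. By Proposition \ref{restrict}, the equivariant assembly for the geometric field $Fk$ is an equivalence mod $l$. Theorems \ref{equivariant} and \ref{nonabelian} give the first assertion.

For the converse we may work mod $l$. By the second part of Proposition \ref{restrict} and a transfer argument, the homotopy groups of the fiber of $\alpha^{rep}/l$ at an open subgroup inject into those at a Sylow $l$-subgroup of it. By the first part, it is then enough to treat the $G$-fixed points when $G$ is pro-$l$ and $G^0$ is abelian. Our hypothesis and the Artin--Schreier theorem make $\Delta$ torsion free.

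By Lemma \ref{descend} we can choose elements $a_i\in F^*$ giving a basis of $(Fk)^*/l$. Define $\Pi$, the group $X=\Pi[1/l]/\Pi$ and the lines $L_q=k\cdot a^q$ as in Section \ref{surj}. Restriction identifies $X$ with the character group of $G^0$.

Let $U$ be open in $G$. Every character of $U\cap G^0$ is the restriction of some $L_q$, and so is $U$-invariant. Decomposing a representation of $U$ into weight spaces and applying Hilbert's Theorem 90, we see that it is a sum of lines $L_q$. In particular $\cA^G\simeq Kk_0[X]$.

Let $\mathbb S$ be the sphere spectrum, and put $\mathcal N=\cA\wedge_{\mathbb S[\Pi[1/l]]}\mathbb S$, where $q$ acts through $L_q$. We have just shown that $\pi_0\mathcal N$ is the constant Green functor $\Z$. Also $\cH\wedge_\cA\mathcal N=\cH\wedge B\Pi[1/l]_+\simeq\cH$. So $\cA^\wedge\simeq\mathcal N^\wedge_l$. As in (\ref{factor}), the map $(\alpha^{rep})^G$ is then the $l$-completion of
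$$\mathcal N^G=Kk_0[B\Pi]=\bigvee_J\Sigma^{|J|}Kk_0\longrightarrow KF.$$
Here $J$ runs over the finite sets of indices, and the map on the $J$-th summand is multiplication by the symbol $a_J$ formed from the $a_i$ with $i\in J$.

The $a_J$ restrict to a basis of $H^*(G^0,\Fl)$. By the Hochschild--Serre spectral sequence, they form a basis of $H^*(G,\Fl)$ over $H^*(\Delta,\Fl)$. By Theorem \ref{motivic}, the maps
$$\bigoplus_JH^{i-|J|}(k_0,\Z/l(j-|J|))\longrightarrow H^i(F,\Z/l(j))$$
are therefore isomorphisms. The motivic spectral sequences have finitely many non-zero terms in each total degree. Comparing them shows that $\mathcal N^G\to KF$ is an equivalence mod $l$.
\end{Proof}

We have not settled the converse when $l=2$ and $k_0$ is formally real. In the non-abelian case we have not computed the fiber of $\alpha_F$, and we do not know whether it vanishes mod $l$ after inverting $\beta$.

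\begin{thebibliography}{99}

\bibitem{Barwick} C. Barwick, {\em Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. 304 (2017).

\bibitem{BGS} C. Barwick, S. Glasman and J. Shah, {\em Spectral Mackey functors and equivariant algebraic $K$-theory, II}, Tunisian J. Math. 2 (2020).

\bibitem{C08} G. Carlsson, {\em Derived completions in stable homotopy theory}, J. Pure Appl. Algebra 212 (2008).

\bibitem{C11} G. Carlsson, {\em Derived representation theory and the algebraic $K$-theory of fields}, J. Topology 4 (2011); arXiv:0810.4826.

\bibitem{C13} G. Carlsson, {\em A geometric reformulation of the representational assembly conjecture for the $K$-theory of fields with pro-$l$ absolute Galois group}, arXiv:1309.5649.

\bibitem{CJ} G. Carlsson and R. Joshua, {\em Galois descent for completed algebraic $K$-theory}, arXiv:1309.6045; revised as {\em Algebraic $K$-theory of geometric fields: rigidity}.

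\bibitem{Deligne} P. Deligne, {\em Les constantes des \'equations fonctionnelles des fonctions $L$}, in Lecture Notes in Math. 349, Springer, 1973.

\bibitem{FS} E. Friedlander and A. Suslin, {\em The spectral sequence relating algebraic $K$-theory to motivic cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem{GR} O. Gabber and L. Ramero, {\em Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HS} F. Hebestreit and P. Scholze, {\em A note on higher almost ring theory}, preprint, 2024.

\bibitem{Lyo} G. Lyo, {\em The $l$-adic $K$-theory of a $p$-local field}, arXiv:0903.3032.

\bibitem{Quadrelli} C. Quadrelli, {\em Galois-theoretic features for 1-smooth pro-$p$ groups}, arXiv:2004.12605.

\bibitem{RZ} L. Ribes and P. Zalesskii, {\em Profinite groups}, second edition, Springer, 2010.

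\bibitem{Serre} J.-P. Serre, {\em Linear representations of finite groups}, Springer, 1977.

\bibitem{Suslin} A. Suslin, {\em On the $K$-theory of algebraically closed fields}, Invent. Math. 73 (1983); {\em On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem{Voevodsky} V. Voevodsky, {\em On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{Ware} R. Ware, {\em Galois groups of maximal $p$-extensions}, Trans. Amer. Math. Soc. 333 (1992).

\bibitem{Weibel} C. Weibel, {\em The $K$-book}, Graduate Studies in Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
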